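# Satisfiability of quadratic word equations is NP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every satisfiable quadratic system of word equations has a solution of singly exponential length. Hence satisfiability of quadratic systems is NP-complete. Membership in NP had been open since the work of Robson and Diekert in 1999, even for a single equation.

## 1. Introduction

A system of word equations is *quadratic* if every variable occurs at most twice in it. Its *size* is its number of symbol occurrences. A single equation is *regular* if every variable occurs at most once on each side.

**Previous results.** Robson and Diekert [5] proved that quadratic equations are NP-hard and left membership in NP open. Day, Manea and Nowotka proved NP-completeness for regular-ordered equations [1], and NP membership for some further subclasses [2]. Day and Manea [3] treated all regular equations. Most recently, Yonemoto [4] treated single quadratic equations in which one side repeats no variable, and some other special arrangements.

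For general quadratic equations, the best upper bounds were those for arbitrary word equations: PSPACE [6] and nondeterministic linear space [7]. Over free groups the quadratic problem is NP-complete [8], but that result does not provide solutions in positive words.

**Theorem 1.** There is a polynomial $Q$ such that every satisfiable quadratic system of size $N$, over any alphabet, has a solution of length at most $2^{Q(N)}$. Satisfiability of quadratic systems is NP-complete.

We use mod 2 intersection numbers on surfaces and three published results.

* **(DM)** The Nielsen graph of a regular equation of size $N$ has diameter $O(N^{12})$ [3, Theorem 8.11]. Undoing a Nielsen transformation at most doubles lengths, so a satisfiable regular equation has a solution of length $2^{O(N^{12})}$.
* **(RD)** Given a quadratic system and lengths for its variables in binary, one can decide in polynomial time whether there is a solution with these lengths [5].
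* **(K)** If no edge of a perfect matching of a nonempty finite multigraph is a bridge, then there is an alternating cycle (Kotzig [9]).

**Outline.** Section 3 reduces the problem to single conjugacy equations. Section 4 classifies these under two reversible moves: apart from exceptional cases, a *type* and a *parity* form a complete invariant. Section 5 handles the exceptional cases. Sections 6 and 7 handle the others, by building an equation with the required invariants and a short solution.

Our strips are the classical chains of positions, used in [1]. Shortening a path by means of polynomially many normal forms follows [3]. Treating variables as constants is also used in [4]. Associating surfaces with quadratic equations is classical. The shape of our classification was suggested by the Kontsevich–Zorich classification [10], which we do not use.

## 2. Solutions and their diagrams

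From now on, a *system* is a finite list of ordinary equations $U=V$ and *cyclic equations* $U\sim V$ in which every variable occurs exactly twice. A solution $h$ of $U\sim V$ includes an alignment identifying $h(U)$ and $h(V)$ as cyclic words. We call the two sides upper and lower, and exchange them freely.

Requiring exactly two occurrences loses nothing. Given a quadratic system, take two copies that share the once-occurring variables and no others.

Fix a solution $h$. A *cell* is a position of the word $h(U)$ in one of the equations. Put
$$m(E)=\log_2(1+\text{least number of cells in a solution of }E).$$
Our aim is to bound $m(E)$ polynomially.

A cell has an upper and a lower half. Each half belongs to an occurrence of a constant, or to a position of $h(x)$ in an occurrence of a variable $x$. Glue the two halves that belong to the same position of $h(x)$. The cells then form *strips*. Each strip is either closed or a path between two occurrences of a constant.

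A solution is *clean* if no variable is empty and no strip is closed. A closed strip can be deleted from a solution. So a shortest solution becomes clean once empty variables and empty equations are removed. A *solved system* is a system together with a clean solution.

A *seam* is the boundary between two consecutive cells. A *corner* is the boundary between two consecutive symbols of a side. In cyclic equations, both are read cyclically. Each of the two ends of a seam is a corner or lies inside an occurrence of a variable. Gluing corresponding ends inside variables joins the seams into *threads*.

In a clean solution, every thread is a path between two corners. It runs along an interval of one strip on its left and an interval of one strip on its right.

The *diagram* of a solved system is the following decorated digraph.

* Its nodes are the strips, labelled by their letters.
* Its edges are the threads, directed from left to right.
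* Each strip has an *out-list*. This list starts with one of the strip's two constant occurrences, gives the ends of the outgoing threads in their order along the strip, and finishes with the other constant occurrence. The *in-list* is defined likewise.

A *subdiagram* is obtained by deleting threads and isolated strips.

We use the following **steps**.

1. **Cut.** Replace $U_1U_2=V_1V_2$ by $U_1=V_1$ and $U_2=V_2$, with all four words nonempty. Or replace $U\sim V$, after rotating its sides, by $U=V$. We may first replace one variable $y$ everywhere by $y_1y_2$, in order to cut between $y_1$ and $y_2$ on one side. A cut without such a subdivision is an *event*.
2. **Elimination.** Delete $x=W$, where $x$ does not occur in $W$, and substitute $W$ for the other occurrence of $x$. The inverse operation is also a step. Deleting an equation $a=a$, with $a$ a constant, also counts as an elimination.
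3. **Rolling and unrolling.** Replace $xU=Vx$ by $U\sim V$, or conversely.

The *Nielsen step* $x\mapsto Wx$ changes $xU=WV$ into $xU=V$ and replaces the other occurrence of $x$ by $Wx$. It is a cut followed by an elimination. We also use its mirror image at the right end.

**Lemma 2.** Suppose a step turns $E$ into $E'$. Every solution of $E'$ pulls back to a solution of $E$, and $m(E)\le m(E')+1$. Clean solutions pull back to clean solutions. The two diagrams are the same, except that an event deletes one thread and deleting $a=a$ deletes an isolated strip.

*Proof.* A cut keeps all cells and removes a seam at the end of a thread. The corner there moves to the new corner between $y_1$ and $y_2$. In an event, the seam was the whole thread.

Eliminating $x=W$ removes cells and seams, each of which is glued through $x$ to a surviving one. This shortens strips and threads without changing any order.

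In a solution of $xU=Vx$ with $h(x),h(U)$ nonempty, the gluing along $x$ stacks the cells into $|h(U)|$ columns, according to position modulo $|h(U)|$. The same holds for seams. Collapsing the columns gives a solution of $U\sim V$. Conversely, every nonempty solution of $U\sim V$ arises in this way with $1\le|h(x)|\le|h(U)|$.

In every case, pulling back at most doubles the quantity $1+\#\text{cells}$. ∎

We write $E\rightsquigarrow E'$ for a sequence of steps that deletes no thread or strip. Such a sequence identifies the corners of the two systems. In a Nielsen step $x\mapsto Wx$, the corners inside and just after $W$ travel with $W$.

A *descendant* of a solved system is obtained by cuts and eliminations that respect its solution. Such a cut is possible at every corner. The numbers of corners and seams never increase. We always eliminate equations without corners, so descendants of a system of size $N$ have size at most $3N$. At most $N$ events can occur.

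We say that passing from $E$ to $E'$ *costs* $c$ if $m(E)\le m(E')+c$.

## 3. Cylinders and blocks

A *cylinder* is an equation $U\sim V$, or its unrolled form $xU=Vx$. In both cases we call $U$ and $V$ its sides. We call $x$ the *cross variable*.

A *block* is a family of $k\ge1$ cylinders that can be written, after rolling, as
$$t_iA_i\sim t_{i+1}B_i\qquad(i\in\mathbb Z/k),$$
with specified distinct variables $t_i$. If $k\ge2$, delete the first cylinder and substitute
$$t_2\mapsto sA_1r,\qquad t_1\mapsto rB_1s. \tag{1}$$
This gives a block of $k-1$ cylinders. Repeating, we reach a single cyclic equation, the *merge* of the block. Some variable occurs on both sides of the merge.

**Lemma 3.** A block and its merge are related by $\rightsquigarrow$ in both directions, using $O(k^3)$ steps.

*Proof.* Unroll the cylinders as $P_it_i=t_{i+1}B_is_i$, where $P_i=s_iA_i$. A Nielsen step on $t_{i+1}$ moves $P_i$ from the front of equation $i$ to the place just before $t_{i+1}$ in equation $i+1$. Move $P_1$, eliminate $t_1$, and roll. The result is (1).

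To return, unroll and undo the elimination. Then move $P_2,\dots,P_k$ in turn. Every $P_i$ has now advanced by one equation, and $k-1$ further such turns restore the original system. ∎

**Lemma 4.** A solved system of size $N$ has a descendant consisting of cylinders, reached in $O(N^4)$ steps.

*Proof.* Treat the ordinary equations one at a time. Let $L$ be the current one, and consider the first symbols of its two sides. They are not the same variable, since no strip is closed.

Suppose one of them is a variable occurring on both sides, say $L$ is $xU=V_1xV_2$. If $V_2$ is empty, then $L$ is a cylinder. Otherwise cut after the second $x$. This splits off an unrolled cylinder and leaves an equation shorter than $L$.

Suppose not. If the first symbols have values of equal length, split them off and eliminate them. Otherwise apply $x\mapsto yx$, where $x$ is the symbol with the longer value and $y$ is the other one. If the second occurrence of $x$ is outside $L$, then $L$ gets shorter.

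In the remaining case, $x$ occurs twice on one side of $L$. If $y$ is a variable occurring twice on the other side, the number of variables repeated on one side of $L$ drops. If not, this number is unchanged, $x$ stays in front, and the opposite side gets shorter.

Thus the pair (size of $L$, number of variables repeated on one side) decreases lexicographically within every $O(N)$ steps. So $L$ takes $O(N^3)$ steps. Finished cylinders remain cylinders, because their cross variables are not touched. ∎

Let $\mathcal L$ be a set of cylinders in a solved system $E$ of unrolled cylinders. To *dissolve* $\mathcal L$, cut its equations and their pieces until they have no corners, and eliminate the pieces. This terminates, since each cut removes a seam.

The result $E'$ consists of the other cylinders, with each variable $t$ shared with $\mathcal L$ replaced by a word $\psi(t)$. Make the same replacements in $\mathcal L$, and regard the symbols of the words $\psi(t)$ as constants. Call this system $\mathcal L^*$. Its size is at most the sum of the sizes of $E$ and $E'$.

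**Lemma 5.** The system $\mathcal L^*$ is satisfiable, and dissolving $\mathcal L$ costs $m(\mathcal L^*)$.

*Proof.* The subdivisions and eliminations express every variable of $\mathcal L$ as a word in constants and variables of $E'$. These words make the two sides of each equation identical, so they solve $\mathcal L^*$.

Now take any solution of $\mathcal L^*$, with $a$ cells, and any solution of $E'$, with $b$ cells. Substituting the second into the first solves $E$ with at most $b+a\max(1,b)$ cells. ∎

**Lemma 6.** Let $E$ be a nonempty solved system of cylinders, of size $N$. At cost $O(N^4)$ it has a descendant $E'$ that consists of unrolled cylinders, has fewer seams, and has the following property. If a descendant $E''$ of $E'$, possibly $E'$ itself, consists of unrolled cylinders, and no event occurred between $E$ and $E''$, then $E''$ contains a block.

*Proof.* First open every cylinder, as follows. Cut a cyclic one at any corner. In $xU=Vx$, apply $x\mapsto vx$ as long as $h(x)$ is longer than the value of the first symbol $v$ of $V$. This only rotates $V$, so its total cost is at most $2$, by rolling and unrolling. Then cut after the first $x$ and eliminate $x$. When all cylinders are open, apply Lemma 4 to obtain $E'$.

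For a system of ordinary equations, form a digraph $G$ with one edge for each variable and one for each occurrence of a constant. Identify endpoints just enough that each side is a path, and the two sides of each equation have a common start and a common end.

Suppose no event occurs. Then a cut only subdivides an edge of $G$ and identifies vertices: the other occurrence of $y_1y_2$ keeps the two sides of the cut identified. An elimination deletes an edge parallel to a directed path.

An opened cylinder has the form $U=y_2Wy_1$, with $y_1y_2$ occurring elsewhere. So its start equals its end. Hence, after the openings, every edge of $G$ lies on a closed directed walk. This persists up to $E''$, so the graph $G$ of $E''$ has no bridge.

Form a multigraph $H$ whose vertices are the sides of the cylinders of $E''$. Match the two sides of each cylinder. For each variable other than a cross variable, add an edge between the sides containing it. If a matching edge were a bridge of $H$, the corresponding cross variable would be a bridge of $G$. By (K), $H$ has an alternating cycle, and this is a block. ∎

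**Corollary 7.** Let $E$ be a solved system of cylinders, of size $N$. Suppose $m(\mathcal B^*)\le M$ whenever a block $\mathcal B$ is dissolved in a descendant with fewer seams than $E$. Then $m(E)\le N^2M+O(N^5)$.

*Proof.* Apply Lemma 6, and dissolve blocks until an event has occurred. Each dissolution reduces the number of cylinders, and the system cannot become empty without an event. Repeat this at most $N$ times. ∎

## 4. Single cyclic equations

### 4.1 Type and parity

A *state* is a system consisting of one cyclic equation with a variable on each side. We consider states up to renaming variables and exchanging sides. A variable is *upper*, *lower* or *mixed* according to where its two occurrences lie.

A *gap* is the possibly empty run of constants between consecutive variable occurrences, together with all its corners. Let $\lambda$ pair the two gaps that follow the same variable. Let $\mu$ pair the two gaps that precede the same variable. We call these pairs *slots*.

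The *type* of a state is its set of gaps, with their contents and the two pairings. The alternating $\lambda\mu$-cycles are its *vertices*. Picture a vertex as a circle made of gaps, joined at their left ends by $\lambda$ and at their right ends by $\mu$. With $n$ variables and $v$ vertices, the *genus* is
$$\gamma=n+2-v.$$

The variables of a state define a bijection $\pi$ from $\mu$-slots to $\lambda$-slots. Two states of the same type have the same *parity* if their bijections differ by an even permutation.

**Lemma 8.** Solved states with the same diagram have the same type and parity.

*Proof.* Take two consecutive entries of an out-list that are not the ends of one thread. They are either a constant and the corner following it, or the two corners following a variable. In-lists are symmetric. This determines the type.

For the parity, orient and order the strips. Along a strip, cells alternate with *joints*, the positions of variable values at which cells are glued. List all cells and joints in this order. Their number is congruent modulo 2 to the number of strips.

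Fix a bijection $\theta$ from $\lambda$-slots to $\mu$-slots, and define a permutation $\rho$ of the list. It sends each cell to the next cell of the equation, and each joint to the next joint of its variable. The last joint of a variable corresponds to a $\lambda$-slot, and is sent by $\theta$ to the first joint of a variable. So $\rho$ has one more cycle than $\theta\pi$. It therefore suffices to show that the diagram determines the sign of $\rho$.

The out-lists divide our list into intervals: one of length $2k_f-1$ for each thread $f$ with $k_f$ seams, and one of length $1$ for each $\lambda$-slot. The in-lists give a similar division. The permutation $\rho$ maps the intervals of the first division to those of the second. It reverses the interval of $f$ exactly when the two lists order the ends of $f$ oppositely.

All the lengths are odd. So the sign of $\rho$ is the sign of the permutation of intervals, which the diagram determines, times $\prod_{f\text{ reversed}}(-1)^{k_f-1}$. Going around the equation, the vertical direction of the strips changes exactly at the seams of reversed threads. Hence $\sum_{f\text{ reversed}}k_f$ is even, and the diagram determines the product too. ∎

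### 4.2 Restrictions and links

To *freeze* a variable is to treat it as a constant. Freezing all variables outside a set gives the *restriction* to that set. Each side must keep a variable.

A *link* $e$ is a bijection $g\mapsto h$, $g'\mapsto h'$ from a $\mu$-slot to a $\lambda$-slot. A state *contains* $e$ if some variable $x$ occurs as $gxh$ and $g'xh'$. Freezing $x$ gives the *remainder*.

The type $\tau/e$ of the remainder depends only on the original type $\tau$ and on $e$: open the two slots and concatenate the gaps as $e$ prescribes. This type is defined unless gaps are thereby concatenated into a circle. States of type $\tau/e$ correspond to states of type $\tau$ containing $e$, and this correspondence respects equality of parity.

There are three kinds of link.

* A *joining* link has its slots on different vertices. It merges them and keeps the genus.
* For two slots on one vertex, one of the two possible links keeps the vertex whole. It is *twisted* and lowers the genus by 1.
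* The other link on those slots splits the vertex and lowers the genus by 2.

If $\lambda g\ne\mu g$, the *crosscap* $c_g$ is the twisted link $\mu g\mapsto g$, $g\mapsto\lambda g$. It corresponds to a factor $xgx$.

A *marked point* is a vertex with two gaps $P,P'$. It corresponds to factors $aPb$ and $aP'b$, where $a,b$ are variables. If $a\ne b$, we *erase* it by replacing both factors with one new variable. Ignoring constants, this is the same as freezing $a$ or $b$.

### 4.3 Moves

A state is *rich* if it has a mixed, an upper and a lower variable. We denote such variables by $z,p,q$, respectively. At a marked point of a rich state we have $a\ne b$, and erasing the marked point preserves richness.

The following **moves** may be applied in any rich restriction of a state.

* **Exchange.** Replace
$$zT_1pT_2pT_3\sim zB_1qB_2qB_3\quad\text{by}\quad zB_3pT_3pT_2\sim zB_2qB_1qT_1. \tag{2}$$
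* **Relocation.** Erase a marked point $\{P,P'\}$ and insert it on any variable $x$. That is, replace the two occurrences of $x$, in either order, by $x_1Px_2$ and $x_1P'x_2$.

Both moves are reversible and preserve the type. They change $\pi$ by a 3-cycle or not at all, so they preserve parity. States connected by moves are *equivalent*.

**Lemma 9.** If a move turns $E$ into $F$, then $E\rightsquigarrow F$ in $O(1)$ steps, with all corners travelling with their gaps. Thus $|m(E)-m(F)|=O(1)$, and $E$ and $F$ have clean solutions with the same diagrams.

*Proof.* For an exchange, unroll to
$$pT_2pT_3zT_1s=sB_3zB_1qB_2q.$$
Apply $p\mapsto sB_3p$ on the left and $q\mapsto qT_1s$ on the right. This gives
$$pT_2sB_3pT_3\,z=z\,B_1qT_1sB_2q.$$
Roll, and rename $s$ as $z$.

For a relocation, let $D:U\sim V$ be the state with the marked point erased. Let $M^+(D)$ be the system
$$U\sim wP',\qquad wP\sim V,$$
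and let $M^-(D)$ be the same with $P,P'$ interchanged. For each mixed variable $z$, these are blocks with specified variables $z,w$. Their merges are the two insertions on $z$. By Lemma 3, those insertions and the systems $M^\pm(D)$ lead to each other.

Next, write $U=xU'$, starting at any upper occurrence of a variable. Unroll the first equation of $M^+(D)$ to $sU'x=wP's$, apply $x\mapsto xP's$, and eliminate $w$. This inserts the marked point on $x$, with $P$ at the chosen occurrence. So $M^+(D)$, and likewise $M^-(D)$, leads to both insertions on any upper variable $p$.

Finally, take an insertion on $p$ and apply (2) with $p_2$ in the role of $p$. The factors $p_1P$ and $p_1P'$ now precede $z$. So we get an insertion on $z$ in the exchanged state $D'$, and both orders arise.

Thus each of $M^\pm(D)$ leads, through the insertions on $p$, to both of $M^\pm(D')$. Exchange is an involution, so the same argument leads back. Lower variables are symmetric. Hence all insertions lead to each other in $O(1)$ steps. ∎

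### 4.4 Classification

In this subsection we ignore the contents of gaps. Automorphisms of a type act on its states and respect equivalence. If there is one vertex, they act transitively on the gaps. An automorphism preserves parity exactly when it induces an even permutation of the set of all slots.

The state on the left of (2), with three variables, has one vertex: the hexagon
$$T_1,T_2,T_3,B_3,B_2,B_1.$$
A rich state of this type is determined by which gap is $T_1$. Exchange moves and swapping the sides bring every gap to that position. So **all rich states of the hexagon type are equivalent.**

Now add a fourth variable $y$. Its occurrences lie in two gaps of the hexagon, at some distance $d$.

* If $d=0$, then $y$ forms a crosscap with rich remainder. There is one vertex.
* If $d=1$, there is a marked point.
* If $d=2$, moves bring the two gaps to $T_1,T_3$. This gives $zyppy\sim zqq$, where $p$ forms a crosscap with rich remainder. There is one vertex.
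* If $d=3$, moves give $zypp\sim zqqy$, which has two vertices.

A *core* is a set of four variables whose restriction is rich and has one vertex. A state with a core is *strong*; its genus is at least 5. By the cases $d=0,2$, a rich state is strong if it has two upper variables, or two lower variables, whose occurrences do not alternate.

**Lemma 10.** Consider the type with one vertex and eight gaps, and fix a parity.

1. Its rich states of that parity form one nonempty equivalence class.
2. The gaps $g$ for which this class contains a state with $c_g$ and rich remainder are four alternate gaps of the octagon.
3. For every gap $t$, the class contains a state of the form $zpp\sim zqqrr$ or $zpp\sim zqrrq$ in which $t$ is the gap following the upper $z$.

*Proof.* The states with $c_g$ and rich remainder lie in one class $[g]$, by the hexagon case. By the list above, every rich state lies in some $[g]$.

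Both forms in part 3 can be labelled with any prescribed $t$. In the first, the gaps inside $qq$ and $rr$ are at distances 2 and 4 from $t$. Hence $[g]=[g']$ whenever $g,g'$ are at distance 2.

A reflection exchanging two adjacent gaps acts on the slots by three transpositions. So adjacent gaps give classes of opposite parity. This proves parts 1 and 2. In the second form, the gap inside $rr$ is at distance 3 from $t$. So the two forms have opposite parities, proving part 3. ∎

We use the following observation several times.

**(∗)** Suppose a type has a marked point, and let $e$ be a link from another vertex to it. One relocation makes any rich state contain $e$, with rich remainder. If the state was strong, the remainder is strong.

Indeed, the remainder is the erased state, up to constants. A core cannot contain both variables of a marked point, so it survives the erasure.

**Proposition 11.** Every type of genus at least 5 has strong states of both parities. Two strong states with $n$ variables, of the same type and parity, are connected by $O(n)$ moves.

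*Proof.* We first prove this without the bound on the number of moves, by induction on $n$. Lemma 10 is the case $n=4$. Let $n\ge5$, and fix a type $\tau$ and a parity.

Call a link $e$ *admissible* if $\tau/e$ is defined and has genus at least 5. Joining links are admissible, and so are twisted links when $v=1$. By induction, the states of our parity that contain an admissible $e$ and have strong remainder exist and lie in one class $[e]$. This proves existence.

Every strong state lies in some $[e]$: take a variable outside a core. If $v\ge2$, we may take $e$ joining, since freezing all variables outside the core leaves one vertex. It remains to show that these classes coincide.

By (∗), we may assume there is no marked point. Call admissible links $e,e'$ *compatible* if they use different slots and $\tau/e/e'$ has genus at least 5. By induction, compatible links have $[e]=[e']$.

*Case $n=5$, $v=1$.* Number the gaps around the vertex by $\mathbb Z/10$. For admissible $e$, at most two gaps of the octagon $\tau/e$ are concatenations. By Lemma 10(2), $[e]=[c_g]$ for some original gap $g$.

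Apply Lemma 10(2) to $\tau/c_0$. It gives $[c_0]=[c_d]$ either for all $d\in\{3,5,7\}$ or for all $d\in\{2,4,6,8\}$. All automorphisms of the decagon preserve parity. So $[c_g]=[c_{g+d}]$ for all $g$ and the same set of $d$. In the first alternative we are done.

In the second, take the twisted link $e$ on the slots $\{0,1\}$ and $\{5,6\}$. The reflection $g\mapsto1-g$ fixes it. Thus $[e]=[c_g]$ implies $[c_g]=[c_{1-g}]$, which connects even gaps to odd gaps.

*Case $n=5$, $v=2$.* The vertices are a hexagon and a square. Number the gaps of the square by $\mathbb Z/4$, and consider both parities. For $g$ in the square, $\tau/c_g$ is a hexagon and a marked point. By (∗), its rich states lie in one class $\langle g\rangle$. Reflections of the square change parity, so $\langle g\rangle$ and $\langle g+1\rangle$ have opposite parities.

If a joining link $e$ uses the slot $\{i,i+1\}$, Lemma 10(2) shows that $[e]$ is $\langle i+2\rangle$ or $\langle i+3\rangle$. Choose joining links $e,e'$ using $\{0,1\}$ and $\{2,3\}$ and different slots of the hexagon, with $e'$ twisted in $\tau/e$. A rich state of the hexagon type $\tau/e/e'$ shows that $[e]=[e']$ in one parity. Therefore $\langle g\rangle=\langle g+2\rangle$ in that parity. A reflection gives the same in the other.

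*Case $n\ge6$, $v=1$.* Here $\gamma\ge7$. An admissible splitting link is compatible with a twisted link of $\tau$ that joins the two resulting vertices. A twisted link is compatible with $c_g$ for every gap $g$ outside its slots. In particular, $c_g$ is compatible with $c_{g+2}$ and $c_{g+3}$. So all classes coincide.

*Case $n\ge6$, $v=2$.* Here $\gamma\ge6$. Orient both vertices. Of the two joining links on a given pair of slots, one respects the orientations and one does not. Links of opposite sorts on different slots are compatible, since each is twisted after the other is frozen.

One vertex has at least four slots and the other at least six. So any two joining links leave free a $\lambda$-slot and a $\mu$-slot on different vertices. Hence any two links of one sort are compatible with a common link of the other sort, and all classes coincide.

*Case $v\ge3$.* Joining links that use different slots and join different pairs of vertices are compatible. Any other two joining links are compatible with a common link on a further pair of vertices, because every vertex has at least two slots of each kind.

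*The number of moves.* We show that $O(1)$ moves make any strong state contain a link depending only on its type, with strong remainder, unless $n\le6$. Induction then gives the bound.

If there is a marked point, use (∗). If there is none and $\gamma=5$, then $v\le n/2$ gives $n\le6$. Otherwise fix a gap $g$.

Take a minimal set of variables that contains a chosen core and whose restriction has genus at least 6. By minimality, this restriction has genus at most 7 and no marked point. So it has at most 10 variables. Add the variables adjacent to $g$. If $\lambda g$ and $\mu g$ now lie in one gap, also add a variable between them.

In this restriction $c_g$ is admissible, so moves produce $c_g$ with strong remainder. Their number is bounded, since there are finitely many states with at most 13 variables. ∎

A rich state is *symmetric* if it has just one upper variable $p$ and one lower variable $q$, and its lower side is the reversal of its upper side with $p$ renamed $q$. Constants are still ignored.

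**Lemma 12.** Every rich state is at most one move from a strong state, or becomes symmetric when its marked points are erased. For each type with $n$ variables, there are $O(n^3)$ states such that every rich state is within $O(n)$ moves of one of them.

*Proof.* For the first claim, we may assume that the state has no marked point and is not strong.

Suppose some rich restriction has a marked point, with factors $aPb$ and $aP'b$. Choose one with $|PP'|$ minimal. Some frozen variable $u$ occurs in $P$, say. It does not occur in $P'$, since otherwise $a,u$ would give a shorter choice. By symmetry, assume that the other occurrence of $u$ is in $P$ or on the upper side.

Relocate the marked point onto $p$. The upper side becomes
$$zT_1\,p_1Pp_2\,T_2\,p_1P'p_2\,T_3,$$
or the same with $P,P'$ interchanged. Choose the second order if the other occurrence of $u$ is in $T_3$, and the first otherwise. Then $u$ and $p_1$ are upper variables that do not alternate. The new state is strong.

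Suppose instead that no rich restriction has a marked point. Fix $z,p,q$. Every other variable has $d=3$, so it occurs in $T_i$ and $B_{4-i}$ for some $i$. Two variables occurring in the same order in $T_i$ and $B_{4-i}$ would give a marked point in a rich restriction. So the state is symmetric.

For the second claim, use (∗) to freeze fixed links until no marked point remains. The remainder is at most one move from a strong state, and Proposition 11 applies, or it is symmetric.

There are $O(n)$ unlabelled symmetric states. Each has at most two vertices, because identifying every gap with its mirror image connects all gaps under $\lambda$ and $\mu$. So each has at most $(2n)^2$ labellings by a given type. ∎

Call a state *large* if it has genus at least 7 and is at most one move from a strong state. Call a block *rich* or *large* if its merge is, after freezing the variables that occur only once in the block. Both properties survive the dissolution of other cylinders, since the old merge is then a restriction of the new one, up to constants.

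## 5. Blocks that are not large

In this section, bounds on $m$ for a block refer to a satisfiable system consisting of that block.

**Lemma 13.** For a block that is not rich, $m$ is polynomially bounded in the size.

*Proof.* Its merge $U\sim V$ has a mixed variable, so we may assume it has no lower variable. Comparing lengths shows that the upper variables contribute at most $|V|$ letters to $h(U)$. Substitute their values and unroll. The result is a regular equation of linear size. Apply (DM) and Lemma 3. ∎

For a system $E$, erase all constants and consider any solution of the result, allowing empty values. All strips are now closed. Call a strip *reversing* if it traverses two cells joined by a seam in opposite vertical directions. Let $\nu(E)$ be the supremum of the number of reversing strips over these solutions.

**Lemma 14.**

1. No step increases $\nu$.
2. Suppose the equations of $E$ are divided into $E_1$ and $E_2$, with shared variables frozen. Then $\nu(E_1)+\nu(E_2)\le\nu(E)$.
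3. A rich block has $\nu\ge1$.
4. A rich block that is not large has $\nu\le6$.

*Proof.* The pull-backs of Lemma 2 keep distinct reversing strips distinct and reversing. Indeed, each seam either survives or is represented by a seam glued to it. This proves part 1. For part 2, make the shared variables empty.

For parts 3 and 4, we may pass to the merge, by part 1 and Lemma 3. For part 3, give $p$ and $q$ the same one-letter value and make all other variables empty.

For part 4, write the two sides, without constants, on the boundary circles of an annulus. Glue equally named edges. This gives a closed connected surface with Euler characteristic $v-n=2-\gamma$. Drawing one arc across the annulus for each cell turns the strips into disjoint closed curves.

On a reversing strip, travel from the middle of one of the two adjacent cells to the middle of the other, and return across their seam. This loop crosses upper and lower variables an odd number of times in total, so it is one-sided. Loops from different strips are disjoint. Their mod 2 intersection matrix is therefore the identity, so they are independent in the first homology group mod 2. That group has dimension $\gamma$, so $\nu\le\gamma$.

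By Lemma 12, it remains to treat symmetric states; erasing marked points does not change $\nu$. Here every solution has $|h(p)|=|h(q)|$. So the drawing can be made invariant under a half-turn $\iota$ of the annulus that exchanges its boundary circles.

The quotient of the surface by $\iota$ is a disc in which each mixed edge is folded at its midpoint and the two $p$-edges are glued. It is a projective plane. Each of our loops projects to a loop crossing $p$ an odd number of times, and any two such loops in the projective plane meet.

Among three reversing strips, however, there are two that $\iota$ does not exchange. Their loops would have disjoint projections. Hence $\nu\le2$. ∎

**Proposition 15.** For each fixed $k$, $m(E)$ is polynomially bounded for satisfiable systems with $\nu(E)\le k$. Consequently, $m$ is polynomially bounded for all blocks that are not large.

*Proof.* Use induction on $k$. Pass to a solved system and apply Lemma 4. Neither operation increases $\nu$.

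Proceed in rounds until the system is empty. A round begins with Lemma 6. Then, as long as no event has occurred in the round, choose a block.

* If it is not rich, dissolve it. This has polynomial cost by Lemmas 5 and 13.
* If it is rich, dissolve all other cylinders together and end the round. By Lemma 14 they have $\nu\le k-1$, so the cost is polynomial by induction. This case does not arise when $k=0$.

Each round has polynomial cost and reduces the number of seams. At most $N$ rounds contain an event.

Consider a run of consecutive rounds without events. Their results are rich blocks $\mathcal B_1,\dots,\mathcal B_r$ with the same diagram. By Lemma 8, their merges have the same type. By Lemmas 3, 9 and 12, they fall into $O(N^3)$ groups, within each of which $m$ varies only polynomially.

Starting from $\mathcal B_1$, jump to the last member of the current group, follow one round, and repeat. Each group is visited at most once. So $m(\mathcal B_1)\le m(\mathcal B_r)+N^{O(1)}$. Adding the costs of all runs proves the first claim. The second follows from Lemmas 13 and 14(4). ∎

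## 6. Ears

Let $\Gamma'$ be a subdiagram of $\Gamma$ in which every strip has an incoming and an outgoing thread. Its gaps are read from its lists as in Lemma 8.

An *ear* is a directed path that starts and ends at strips of $\Gamma'$, possibly the same one. Its threads and its pairwise distinct interior strips lie outside $\Gamma'$. Let $C$ be the word spelled by the interior strips.

Adding the ear inserts its first thread into an out-list of $\Gamma'$. There are two possibilities.

* It is inserted between a constant occurrence $\alpha$ and the corner $\kappa$ following it. We say that the ear *leaves at* $\alpha$.
* It is inserted between two threads. Then let $\kappa$ be either neighbouring corner. It is the first corner of its gap.

Symmetrically, the last thread determines a corner $\kappa'$. Either $\kappa'$ precedes a constant occurrence $\beta$, and the ear *enters at* $\beta$, or $\kappa'$ is the last corner of its gap.

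The ear is *bad* if it leaves at $\alpha$ and enters at $\beta$, both in one gap, with $\beta$ equal to or before $\alpha$. Otherwise it is *good*. For a good ear, $\kappa'$ never strictly precedes $\kappa$ in the same gap.

**Lemma 16.** Let $\Gamma$ have at most $N$ corners. Suppose $\Gamma'$ is the diagram of a solved strong state $D$ of genus at least 7. Then $\Gamma'$ with a good ear added is the diagram of a solved strong state $F$ of genus at least 7, with $m(F)\le m(D)+O(N)$.

*Proof.* *Preparation.* We first arrange that $\kappa$ and $\kappa'$ lie, in this order, in one gap of the restriction to a core. Let $K,K'$ be their gaps in $D$. If $K=K'$, this already holds.

Otherwise, use the link $e$ with $K\mapsto K'$. It closes a circle in only two cases.

* If $\mu K=\lambda K'=g$, use $c_g$ instead. It produces the gap $KxgxK'$.
* If $\{K,K'\}$ is a marked point, first use a joining link from it to a vertex with at least four gaps. The gaps containing $K,K'$ are then distinct and do not form a marked point, so the previous cases apply.

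The genus drops by at most 2. By Proposition 11, $O(N)$ moves make $D$ contain these links with strong remainder.

By Lemma 10(3), we may further assume that the core has the form $zpp\sim zqqrr$ or $zpp\sim zqrrq$, with $\kappa,\kappa'$ between $z$ and the first $p$. By Lemma 9, these moves keep the diagram and change $m$ by $O(N)$.

The ends of the ear's threads form two rows, one on each side of its interior strips. One end of the first thread is next to $\kappa$ in its out-list. One end of the last thread is next to $\kappa'$ in its in-list. There are two cases, according to whether these two ends lie in the same row. If there was a choice of $\kappa$ or $\kappa'$, we make it beforehand so that they do.

*Same row.* Write $D$ as $XY\sim V$, where $X$ runs from $\kappa$ to $\kappa'$ and may be empty. Consider
$$YC\sim wC,\qquad Xw\sim V.$$
Every solution of $D$ extends by $h(w)=h(Y)$, with the first equation aligned letter by letter. The cells under $Y$ only lengthen existing strips. The cells and corners of $C$ add exactly the ear.

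The word $Y$ contains $z$, so these cylinders form a block with specified variables $z,w$. Write $Y=Y_1zY_2$ and $V=zV'$. The merge is
$$F:\quad sY_2CY_1uX\sim uCsV'.$$
It has the old core, with $s$ in place of $z$.

*Different rows.* Now the ear leaves at a constant $\alpha$ and enters at a later constant $\beta$. Write $D$ as
$$\alpha X\beta U_1pU_2pU_3zU_4\sim zV.$$
Consider
$$xXyU_1pU_2pU_3zU_4\sim zV,\qquad \alpha Cy=xC\beta. \tag{3}$$
Every solution of $D$ extends by $h(x)=\alpha$ and $h(y)=\beta$, and the second equation adds exactly the ear. Put
$$F:\quad XyU_2pU_4\alpha CyU_3z\sim zC\beta U_1pV.$$
Unroll $F$ with cross variable $s$. At the right end, apply $z\mapsto zVs$, then $p\mapsto pU_3z$, then $y\mapsto yU_1p$. The result is
$$sXyU_1pU_2pU_3zU_4\,\alpha Cy=zVs\,C\beta.$$
Subdivide $s$ into $sx$, cut before $\alpha$, and roll. This gives (3). So $F\rightsquigarrow(3)$, and $F$ has a solution with the required diagram.

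In $F$, the variable $z$ is mixed, $y$ is upper, and $q,r$ are lower variables that do not alternate. So $F$ is strong.

In both cases, Lemma 2 gives the bound on $m(F)$. There is one more variable than in $D$. The vertex circles are cut at $\kappa,\kappa'$ and the four ends are reconnected, so there is at most one more vertex. Hence the genus does not decrease. ∎

We next give a geometric criterion for the existence of good ears.

Build a surface from $\Gamma$ as follows. Take a rectangle for each strip, with its horizontal edges representing the two constant occurrences. For each thread, attach a band from the right edge of its tail rectangle to the left edge of its head rectangle. The bands are disjoint, and their order and twisting are given by the lists. Rectangles and bands are called *tiles*, and are fibred by vertical segments. An arc is *directed* if it crosses the fibres from left to right.

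A *track* for $\Gamma'$ chooses, in each tile of $\Gamma'$, the region between two disjoint directed arcs crossing the tile. These arcs are its *borders*. We require three things:

* each band region ends within the adjacent rectangle regions;
* each border in a rectangle continues at both ends into a border in a band;
* the borders form no closed curve.

The borders concatenate into *walls*, which correspond to the gaps of $\Gamma'$. On a vertical edge of a rectangle region, an interval between two consecutive band regions is a *cusp*. Every wall starts and ends at a cusp.

A *witness* is a simple directed arc from a cusp to a cusp that is otherwise disjoint from the track. Tiles outside $\Gamma'$ are *new*. While a witness avoids new tiles, it runs alongside a single wall. For a family $\mathcal A$ of witnesses, let $\Gamma'(\mathcal A)$ be $\Gamma'$ together with all tiles they cross.

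**Lemma 17.** For every finite family $\mathcal A$ of disjoint witnesses, $\Gamma'(\mathcal A)$ is obtained from $\Gamma'$ by successively adding good ears.

*Proof.* Put $\Gamma''=\Gamma'(\mathcal A)$, and use induction on its number of new threads. Assume there is at least one.

Suppose a witness $\delta$ belongs to $\mathcal A$ or is disjoint from it, and
$$\Gamma'\subsetneq\Gamma'(\delta)\subsetneq\Gamma''. \tag{4}$$
Thicken $\delta$ slightly, add it to the track, and take the convex hull in every fibre of every tile. This is a track for $\Gamma'(\delta)$. Indeed, an extreme arc in a rectangle remains extreme in the adjacent bands, and each new wall is part of an old wall or of an edge of the thickened $\delta$.

Every crossing of a tile by another witness lies entirely inside or entirely outside the new track. So the pieces outside it are witnesses for the new track, and they cover the rest of $\Gamma''$. Two applications of the induction hypothesis finish this case.

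We may therefore assume that a single witness $\omega$ has $\Gamma'(\omega)=\Gamma''$. Choose one with the fewest tile crossings, and replace $\mathcal A$ by $\{\omega\}$.

If two passages of $\omega$ through a tile have nothing between them, we can form a *shortcut*. Run parallel to $\omega$ up to the earlier passage, on the side facing the later one. Cross the space between them, and run parallel to the rest of $\omega$. This is a shorter witness disjoint from $\omega$.

If $\omega$ crosses a new tile twice, take a shortcut there. It uses a new thread, so by minimality it satisfies (4). Otherwise, $\omega$ consists of ears with disjoint interiors, alternating with runs alongside walls.

Suppose there are at least two ears. Take a run between two of them, and look from it towards the track in one rectangle. If the first thing met is another run, take the shortcut. If it is the track, run parallel to $\omega$ up to this point, on the side facing the track, and then follow the wall closely to its final cusp. Either way we get a witness disjoint from $\omega$ that uses some but not all of the ears. It satisfies (4).

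Finally, suppose there is just one ear, and that it is bad. The initial run follows a wall from its start to $\alpha$. The final run follows the same wall from $\beta$ to its end. At $\beta$, the final run arrives through a new band, so it is farther from the wall than the initial run. At $\alpha$, the initial run departs through a new band, so it is the farther one. The two runs therefore cross, although $\omega$ is simple. So the ear is good. ∎

## 7. Large blocks and the main theorem

**Proposition 18.** For a satisfiable system consisting of a large block, $m$ is polynomially bounded in the size.

*Proof.* By Lemma 3, consider a large state $E$ of size $N$. Remove the variables that are empty in a shortest solution, which leaves $m$ unchanged. We first treat the case that the result is still large, so that $E$ is a solved large state.

*A descendant with a short solution.* Among $E$ and its descendants consisting of one large block, choose $\mathcal B$ with the fewest seams. No descendant of $\mathcal B$ that consists of unrolled cylinders and has fewer seams contains a large block. Otherwise, dissolving the other cylinders would contradict the choice of $\mathcal B$. Corollary 7 and Proposition 15 give
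$$m(\mathcal B)\le N^{O(1)}.$$
If $\mathcal B=E$, we are done. Otherwise its cylinders have the form $xU=Vx$.

In each cylinder, replace $h(x)$ by $h(V^3x)$. Nielsen steps at both ends can now rotate $V$ to begin with a variable and $U$ to end with a variable. This changes $m(\mathcal B)$ by $O(N)$. Now no constant occurs at an end of an equation.

Pull this solution back to a clean solution of $E$. Let $\Gamma$ be its diagram, and let $\Gamma_0\subseteq\Gamma$ be the diagram of $\mathcal B$.

*Good ears from $\Gamma_0$ to $\Gamma$.* The cyclic sequence of cells and seams of $E$ draws a simple closed directed curve in the surface of $\Gamma$. It crosses every tile.

We reached $\mathcal B$ by cuts and eliminations only. So the cells and seams of $\mathcal B$ are a subset of those of $E$. Thicken the corresponding pieces of the curve, and take their fibrewise convex hull in each tile.

This is a track for $\Gamma_0$. Indeed, a surviving seam has surviving cells on both sides. The extreme surviving cells of a strip are those at its constant occurrences in $\mathcal B$. Both seams of such a cell survive, since no constant is at an end of an equation. No wall is closed, since $\mathcal B$ has no cyclic equation.

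The pieces of the curve outside this track are disjoint witnesses, and they cover the rest of $\Gamma$. By Lemma 17, $\Gamma$ is obtained from $\Gamma_0$ by adding at most $N$ good ears.

*Returning to $E$.* Merge $\mathcal B$ and apply at most one move. This gives a solved strong state of genus at least 7, with diagram $\Gamma_0$ and polynomially bounded $m$. Repeated use of Lemma 16 gives a solved strong state $F$ with diagram $\Gamma$ and $m(F)\le N^{O(1)}$.

By Lemma 8, $E$ and $F$ have the same type and parity. By Proposition 11, they are connected by $O(N)$ moves. Lemma 9 gives $m(E)\le m(F)+O(N)$.

*The remaining case.* Together with Proposition 15 and Lemma 3, we have now proved a polynomial bound for every block that has a clean solution.

Whenever a block $\mathcal L$ is dissolved in a solved system, the solution of $\mathcal L^*$ from Lemma 5 is clean. Its values are nonempty, and a closed strip in it would give a closed strip in the solved system. So Lemma 4 and Corollary 7 give a polynomial bound for **every** solved system.

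In particular, this bound applies to $E$ after its empty variables are removed, whether or not the result is large. ∎

*Proof of Theorem 1.* Given a satisfiable quadratic system, double it as in Section 2 and pass to a solved system. Lemma 4 turns it into cylinders at polynomial cost. By Propositions 15 and 18, dissolving any block has polynomial cost. Corollary 7 therefore bounds $m$ by a polynomial in $N$. This proves the length bound.

For membership in NP, guess the lengths of the variables in binary and apply (RD). NP-hardness holds already for single regular-ordered equations [1]. ∎
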